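\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Delaunay's theorem for Serrin's problem]
{Delaunay's theorem for Serrin's overdetermined problem in every dimension}
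\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all domains $\Omega\subset\R^N$, $N\ge2$, which lie within bounded distance of a line and carry a positive solution of
$$
-\Delta u=1\quad\text{in }\Omega,\qquad u=0,\quad \de_\nu u=\mathrm{const}\quad\text{on }\de\Omega .
$$
Up to similarity, they are the ball, the straight cylinder, and the members of a single real analytic family of periodic domains of revolution. This family is parametrized by the neck size. It begins with the local branch found by Fall, Minlend and Weth, and it ends in a chain of tangent balls.
\end{abstract}

\maketitle

\section{Introduction and main results}

We call a connected open set $\Omega\subset\R^N$ of class $C^2$ a \emph{Serrin domain} if there is a positive function $u\in C^2(\overline\Omega)$ with
\begin{equation}\label{eq:serrin}
-\Delta u=1\quad\text{in }\Omega,\qquad u=0,\quad\de_\nu u=-1\quad\text{on }\de\Omega,
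\end{equation}
where $\nu$ is the outer unit normal. Any other constant Neumann datum is reduced to $-1$ by a dilation. By the theorem of Serrin \cite{Se}, for which Weinberger \cite{We} gave a second proof, the bounded Serrin domains are the balls of radius $N$.

For unbounded domains, surfaces of constant mean curvature suggest what to expect. The unduloids of Delaunay \cite{De} form a one-parameter family joining a cylinder to a chain of spheres. Korevaar, Kusner and Solomon \cite{KKS} showed that there are no other noncompact properly embedded examples inside a solid cylinder. Delaunay's classification amounts to integrating an ordinary differential equation. Problem \eqref{eq:serrin}, in contrast, remains a free boundary problem in two variables when rotational symmetry is imposed.

Periodic domains for an overdetermined problem were first obtained by Sicbaldi \cite{Si} and Schlenk and Sicbaldi \cite{SS}, for the equation $-\Delta u=\lambda u$. See \cite{DPW,RSW} for other nonlinearities. To describe what is known about \eqref{eq:serrin}, let $N=n+1$ and
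$$
\Omega_\phi:=\{(z,t)\in\R^n\times\R:\ |z|<\phi(t)\}.
$$
Fall, Minlend and Weth \cite[Theorem 1.1]{FMW} proved that a local curve of periodic Serrin domains $\Omega_\phi$ bifurcates from the cylinder $\phi\equiv n$ at the period $2\pi n/\lambda_*$. Here $\lambda_*$ is the positive root of $\lambda h'(\lambda)=h(\lambda)$, where $h''+\frac{n-1}{\lambda}h'=h$, $h(0)=1$, $h'(0)=0$.

The planar case has since been settled. D\'avila, del Pino, Musso and Wheeler \cite{DDMW} found examples near a chain of discs. Cerezo, Fern\'andez and Mira \cite{CFM} constructed, in terms of elliptic functions, a family joining the strip to that chain. Hauswirth and Mira \cite{HM} proved that it contains every Serrin band. The last two works rest on holomorphic data and the mKdV hierarchy, which are special to the plane. For $N\ge3$, Ros and Sicbaldi \cite{RS} proved that Serrin domains inside a cylinder are rotationally symmetric. To our knowledge, neither the global behaviour of the branch of \cite{FMW} nor the periodicity or uniqueness of such domains was known. We answer these questions in all dimensions.

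\begin{Theorem}\label{th:family}
Let $n\ge1$, $N=n+1$ and $\alpha\in(0,1)$. For every $\rho\in(0,n)$ there are $T_\rho>0$ and an even, $2T_\rho$-periodic function $\phi_\rho$ such that $\Omega_{\phi_\rho}$ is a Serrin domain and
$$
\phi_\rho'<0\quad\text{in }(0,T_\rho),\qquad \phi_\rho(T_\rho)=\rho .
$$
This family has the following properties.
\begin{itemize}
\item[(i)] The map $\rho\mapsto\bigl(T_\rho,\phi_\rho(T_\rho\,\cdot/\pi)\bigr)\in\R\times C^{2,\alpha}(\R)$ is real analytic, and $\rho\mapsto\max\phi_\rho$ is a decreasing bijection from $(0,n)$ onto $(n,N)$.
\item[(ii)] For $\rho$ near $n$ it is the branch of \cite{FMW}, rescaled to satisfy \eqref{eq:serrin}. In particular, $\phi_\rho\to n$ and $T_\rho\to\pi n/\lambda_*$ as $\rho\to n$.
\item[(iii)] As $\rho\to0$, we have $T_\rho\to N$ and $\phi_\rho(t)\to\sqrt{N^2-t^2}$ in $C^\infty_{\rm loc}(-N,N)$. Thus the domains converge to a chain of tangent balls of radius $N$.
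\end{itemize}
\end{Theorem}

\begin{Theorem}\label{th:class}
Let $\Omega\subset\R^{n+1}$, $n\ge1$, be a Serrin domain within bounded distance of a line. Then, up to a rigid motion, $\Omega$ is the ball of radius $n+1$, the cylinder $\{|z|<n\}$, or $\Omega_{\phi_\rho}$ for exactly one $\rho\in(0,n)$.
\end{Theorem}

Theorem~\ref{th:class} assumes no symmetry, no periodicity, and no bounds on $u$ or on the curvature of $\de\Omega$. For $n=1$ the two theorems recover results of \cite{CFM,HM} by a different method. The paper \cite{FMW} also contains local branches with several periodic variables. These do not stay near a line, and we do not study them.

The proofs use the maximum principle for three quantities. The first is the Jacobian of the pair $(v,u_t)$, where $v$ solves the linearized problem. While this Jacobian keeps a strict sign, the branch can be continued and the gradients of its solutions foliate a phase space. There is one point of the axis at which the maximum principle for the Jacobian fails. To handle it, we need a lower bound for the derivative of the mean curvature along the profile, and this comes from a second quantity, given in Proposition~\ref{prop:mu}. The third is the difference between the stream function of an arbitrary solution and that of the member of the family with the same gradient at the given point.

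Comparing a solution pointwise with a canonical family is an idea which we take from G\'alvez and Mira \cite{GM,Mi}. Stream functions were used, in another way, by Liu, Wang, Wei and Yang \cite{LWWY} to prove uniqueness of the two-ended solution of the one-phase Bernoulli problem. Our a priori estimates use Weinberger's function \cite{We}, and a conserved flux as in \cite{KKS,HM}.

Section~\ref{sec:apriori} contains estimates valid for all domains of revolution. Section~\ref{sec:curv} treats periodic domains and proves the curvature inequality. The linearized problem is studied in Section~\ref{sec:lin}. Theorems~\ref{th:family} and~\ref{th:class} are proved in Sections~\ref{sec:family} and~\ref{sec:class}.

\section{Rotational solutions and a priori estimates}\label{sec:apriori}

A \emph{rotational solution} is a positive solution $u$ of \eqref{eq:serrin} in a domain $\Omega_\phi$, where $\phi:\R\to(0,\infty)$ is bounded and of class $C^2$. By \cite{KN}, $\phi$ is analytic and $u$ is analytic up to the boundary.

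We shall use the following Liouville property of smooth domains inside a solid cylinder, in any dimension.
\begin{itemize}
\item[(L)] If $v$ is smooth up to the boundary, subharmonic and bounded above, and $v^+\de_\nu v\le0$ on the boundary, then $v^+$ is constant.
\end{itemize}
Indeed, $\int\gamma^2|\nabla v^+|^2\le4\int(v^+)^2\gamma'^2$ for every cutoff function $\gamma(t)$, and the right hand side tends to zero for $\gamma(t)=\gamma_1(t/R)$ as $R\to\infty$.

Both $u$ and $\nabla u$ are bounded. To see this, let $d$ be the distance from $x\in\Omega_\phi$ to the boundary. The function $f=u+(|\cdot-x|^2-d^2)/(2N)$ is harmonic and nonnegative in $B_d(x)$. It vanishes at a point of $\de B_d(x)$ where its inner normal derivative is at most $1$. Harnack's inequality gives $f(x)\le2^{N-1}d$, and then $|\nabla u(x)|=|\nabla f(x)|\le N2^{N-1}$.

By (L), $u$ is therefore a function of $r=|z|$ and $t$. We work in the meridian domain $\{0\le r\le\phi(t)\}$, with free boundary $\Gamma=\{r=\phi(t)\}$, and we put
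$$
m=n-1,\qquad \kappa=-\frac{u_r}{r},\qquad e=\kappa-\frac1N,\qquad y=-u_t,\qquad G=1-|\nabla u|^2-\frac2Nu .
$$
We write
$$
\Delta=\de_r^2+\frac mr\de_r+\de_t^2,\qquad \Delta'=\Delta+\frac2r\de_r
$$
for the Laplacians of $\R^n\times\R$ and $\R^{n+2}\times\R$. If $\Delta v$ is constant, then $\Delta'(v_r/r)=0$. In particular $\Delta'\kappa=0$.

On $\Gamma$ we have $\nu=(r\kappa,y)$. Let $s$ be the arclength in the direction $\tau=(-y,r\kappa)$, and define the curvature $k$ by $\de_s\nu=k\tau$. Since $\nabla u=-\nu$ on $\Gamma$, the Hessian in the meridian plane is
\begin{equation}\label{eq:hess}
-q\,\nu\otimes\nu-k\,\tau\otimes\tau,\qquad\text{where}\quad q+k+m\kappa=1 .
\end{equation}
Thus $1-q$ is the sum of the principal curvatures of the boundary. It follows that
\begin{equation}\label{eq:robin}
\de_\nu u_t=qu_t,\qquad\de_\nu u_r=qu_r,\qquad\de_\nu\kappa=\kappa(q-\kappa),\qquad\de_\nu G=-2\tilde q\qquad\text{on }\Gamma,
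\end{equation}
where $\tilde q:=q-\frac1N$.

\begin{Lemma}\label{lem:basic}
Every rotational solution satisfies $G>0$ in $\Omega_\phi$, $\tilde q>0$ on $\Gamma$, and $e>0$ in $\overline{\Omega_\phi}$. In particular, $|\nabla u|<1$ in $\Omega_\phi$ and
\begin{equation}\label{eq:lip}
\phi\sqrt{1+\phi'^2}<N .
\end{equation}
\end{Lemma}

\begin{proof}
We have $-\Delta G=2|D^2u+I/N|^2$ in $\Omega_\phi\subset\R^N$ and $G=0$ on $\Gamma$, so $G\ge0$ by (L). If $G\equiv0$, then $u_{tt}\equiv-1/N$, which is incompatible with $u>0$ on the axis. Hence $G>0$, and $\tilde q>0$ by Hopf's lemma.

The proof of (L), applied to $u_{z_1}$ in $\Omega_\phi\cap\{z_1>0\}$, gives $\kappa\ge0$. Moreover $\kappa>0$ on $\Gamma$. The function $-e$ is thus bounded above and $\Delta'$-harmonic. By \eqref{eq:robin}, its normal derivative is negative at the points of $\Gamma$ where $e\le0$. So $e\ge0$ by (L), and $e>0$ by the strong maximum principle and the same boundary inequality. On $\Gamma$ this is \eqref{eq:lip}.
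\end{proof}

\begin{Lemma}\label{lem:reg}
If $\phi(t_0)\ge\delta>0$, then each derivative of $\phi$ and of $u$ is bounded in the region $|t-t_0|\le\delta^2/(4N)$ by a constant depending only on $n$, $\delta$ and its order.
\end{Lemma}

\begin{proof}
By \eqref{eq:lip}, we have $\phi\ge\delta/2$ and $|\phi'|\le2N/\delta$ for $|t-t_0|\le3\delta^2/(8N)$. The quotient $f=u_t/u_r$ solves the planar problem
$$
\dv(r^mu_r^2\nabla f)=-m\,r^{m-2}u_ru_t,\qquad\de_\nu f=0\quad\text{on }\Gamma .
$$
Since $r/N\le|u_r|\le1$, this problem is uniformly elliptic for $r\ge\delta/4$, with bounded solution and right hand side. After a bi-Lipschitz flattening and a reflection, the De Giorgi--Nash theorem bounds $f$ in some $C^{\beta}$ up to $\Gamma$. As $f=-\phi'$ on $\Gamma$, this bounds $\phi$ in $C^{1,\beta}$. By Schauder theory \cite{GT}, a $C^{j,\beta}$ bound for $\phi$ gives one for $u$, then one for $f$, and hence a $C^{j+1,\beta}$ bound for $\phi$, on slightly smaller regions.
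\end{proof}

The tensor $\mathbb T=(\frac12|\nabla u|^2-u+\frac12)I-\nabla u\otimes\nabla u$ is divergence free, and $\mathbb T\nu=0$ on the boundary. Hence the flux
$$
\cF:=\int_0^{\phi(t)}\Bigl(\frac{u_r^2-u_t^2+1}{2}-u\Bigr)r^m\,dr
$$
is independent of $t$. The field $\mathbb T\,(z,0)-nu\nabla u$ is tangent to the boundary and has divergence $\frac N2G-\mathbb T_{tt}$. Therefore
\begin{equation}\label{eq:poho}
\cB'(t)=\frac N2\int_0^{\phi(t)}G\,r^m\,dr-\cF,\qquad\text{where}\quad\cB(t):=\int_0^{\phi(t)}(ru_r+nu)\,y\,r^m\,dr .
\end{equation}
Note that $|\cF|+|\cB(t)|\le C(n)\phi(t)^n$.

\begin{Lemma}\label{lem:flux}
Every rotational solution has $\cF>0$ and $\inf\phi>0$.
\end{Lemma}

\begin{proof}
Suppose that $\phi$ is bounded away from zero on a half-line. By Lemma~\ref{lem:reg}, translates of $u$ towards that end subconverge to rotational solutions. By Lemma~\ref{lem:basic}, the integral of $G$ in \eqref{eq:poho} is then bounded away from zero on the half-line. Since $\cB$ is bounded, we get $\cF>0$, and this implies $\inf\phi>0$.

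Otherwise, $\phi$ tends to zero along sequences going to both ends. Then $\cF=0$, so $\cB$ is strictly increasing. But $\cB$ tends to zero along both sequences, which is absurd.
\end{proof}

\section{Periodic solutions and a curvature inequality}\label{sec:curv}

A rotational solution is \emph{undulating} if $\phi$ is nonconstant, even, $2T$-periodic and nonincreasing on $[0,T]$. Its \emph{neck size} is $\rho=\phi(T)$. By (L), $u$ is even about $t=0$ and $t=T$. We consider the closed cell
$$
D:=\{0\le t\le T,\ 0\le r\le\phi(t)\},
$$
whose \emph{sides} are the segments at $t=0$ and $t=T$, and we put $\Gamma_0:=\Gamma\cap\{0<t<T\}$. We also use the function
\begin{equation}\label{eq:w}
w:=r^n\Bigl(\frac1n-\kappa\Bigr),\qquad\text{which satisfies}\quad\nabla w=r^m(-u_{tt},u_{rt}).
\end{equation}

\begin{Lemma}\label{lem:mono}
An undulating solution has the following properties.
\begin{itemize}
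\item[(i)] $y>0$ and $\kappa_t>0$ in $D\cap\{0<t<T\}$. In particular, $\phi'<0$ in $(0,T)$.
\item[(ii)] $u_{tt}<0$ and $\kappa<1/n$ on the side $t=0$, while $u_{tt}>0$ and $\kappa>1/n$ on the side $t=T$. In particular, $\phi''(0)<0<\phi''(T)$ and $\phi(T)<n<\phi(0)$.
\item[(iii)] $\nabla u_t$ vanishes at exactly one point $x_*=(0,t_*)$ of $D$, and $0<t_*<T$.
\end{itemize}
\end{Lemma}

\begin{proof}
The harmonic function $y$ vanishes on the sides and is nonnegative and nontrivial on $\Gamma_0$. So it is positive inside, and also on $\Gamma_0$, by \eqref{eq:robin} and Hopf's lemma. The $\Delta'$-harmonic function $\kappa_t=-u_{rt}/r$ vanishes on the sides. On $\Gamma_0$ it equals $(q-k)\kappa y$, by \eqref{eq:hess}, and
\begin{equation}\label{eq:qk}
q-k=2\tilde q+me>0 .
\end{equation}
This proves (i).

Hopf's lemma gives the sign of $u_{tt}$ on the sides, except at their endpoints on $\Gamma$. Suppose that $y_t=0$ at such a point. Since $y$ is odd across the side and $\de_\nu y=qy$, it then vanishes there to third order at least. Its leading Taylor term, a planar harmonic polynomial, would change sign in a quadrant, which is impossible. The signs of $\kappa-1/n$ follow from \eqref{eq:w} and, on the axis, from $u_{tt}=n\kappa-1$. Finally, $u_{tt}$ is strictly increasing along the axis in $D$, and (iii) follows.
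\end{proof}

\begin{Lemma}\label{lem:comp}
Let $(T_i,\phi_i,u_i)$ be undulating solutions with neck sizes $\rho_i\to\rho\in[0,n)$.
\begin{itemize}
\item[(i)] If $\rho>0$, a subsequence converges smoothly to an undulating solution.
\item[(ii)] If $\rho=0$, then $T_i\to N$. Moreover, $\phi_i\to\sqrt{N^2-t^2}$ and $u_i\to(N^2-r^2-t^2)/(2N)$ smoothly in $\{|t|\le t_0\}$, for every $t_0<N$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) In view of Lemma~\ref{lem:reg} and $\phi_i(0)>n>\rho$, we only need an upper bound for $T_i$. For an undulating solution and $f=\sin(\pi t/T)$, we have
$$
0\le\int_Dy^2|\nabla(f/y)|^2r^m=\int_D|\nabla f|^2r^m-\int_{\Gamma_0}qf^2r^m\le\frac T2\Bigl(\frac{\pi^2N^n}{nT^2}-\frac{\phi(T)^m}{N}\Bigr),
$$
which gives the bound.

(ii) By \eqref{eq:lip}, a subsequence of $\phi_i$ converges locally uniformly to a function $\phi$ with $\phi(0)\ge n$. Let $(-T_\infty,T_\infty)$ be the component of $\{\phi>0\}$ containing $0$. Then $\liminf T_i\ge T_\infty$, and $\phi$ is nonincreasing on $[0,T_\infty)$. For $|t|<T_\infty$ the $u_i$ subconverge smoothly to a solution $u$ with $G\ge0$ and $\cF=0$.

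We have $\phi(t)\to0$ as $t\to T_\infty$. Otherwise $T_\infty=\infty$, and translates of $u$ would subconverge to a rotational solution with zero flux, contrary to Lemma~\ref{lem:flux}. So $\cB(0)=0=\cB(T_\infty-)$, and \eqref{eq:poho} gives $G\equiv0$. Hence $D^2u=-I/N$, $u=(N^2-r^2-t^2)/(2N)$ and $T_\infty=N$.

To bound $T_i$ from above, put $\Psi(t)=n\int_0^{\phi_i(t)}y\,r^m\,dr$, so that $0<\Psi\le\phi_i^n$ in $(0,T_i)$. Where $\phi_i\le n/2$, the divergence theorem gives
$$
\Psi'=\phi_i^n-n\phi_i^m\sqrt{1+\phi_i'^2}\le-\frac n2\Psi^{m/n}.
$$
Thus $T_i-t_0\le2\phi_i(t_0)$ whenever $0<t_0<T_i$ and $\phi_i(t_0)\le n/2$. Letting $i\to\infty$ and then $t_0\uparrow N$, we obtain $T_i\to N$.
\end{proof}

\begin{Lemma}\label{lem:qkappa}
An undulating solution satisfies $\kappa-q\le q\kappa$ on $\Gamma$.
\end{Lemma}

\begin{proof}
Let $c=\frac1{nN}$ and $f=|\nabla u|^2+2u(\kappa-c)$. The Hessian of $u$ in $\R^N$ has the eigenvalue $\kappa$ with multiplicity at least $m$. Hence
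$$
|D^2u|^2\ge m\kappa^2+\tfrac12(1-m\kappa)^2=\tfrac1N+\tfrac{mN}2e^2 .
$$
Using $\Delta'u=-1-2\kappa$ and $\Delta'|\nabla u|^2=2|D^2u|^2-4\nabla u\cdot\nabla\kappa+4\kappa^2$, we find
$$
\tfrac12\Delta'f=|D^2u|^2-\kappa+c(1+2\kappa)\ge\tfrac{mN}2e^2-e+c(1+2\kappa)\ge0 .
$$
The last step holds because $c\ge\frac1{2mN}$ if $n\ge2$, and $c=\frac12$ if $n=1$. Since $f$ is periodic and equals $1$ on $\Gamma$, we get $\de_\nu f\ge0$, that is, $\kappa-q\le c$. If $\kappa\ge1/n$, then $c\le q\kappa$. If $\kappa<1/n$, then $\kappa-q\le\kappa-\frac1N\le\frac\kappa N\le q\kappa$.
\end{proof}

We now bound $q_s$ from below. Put $\de=\frac12(\de_r-i\de_t)$, $\db=\frac12(\de_r+i\de_t)$ and
\begin{equation}\label{eq:defmu}
p=-2\de u=r\kappa-iy,\qquad Q=\de p,\qquad a=re,\qquad W=G+2ap,\qquad\mu=\Im\frac{Q}{W^2}.
\end{equation}
By Lemma~\ref{lem:basic}, $\Re W>0$ in $D$. On the axis and on the sides, $Q$ and $W$ are real. On $\Gamma$ we have $Q=\frac12(q-k)p^2$ and $W=2ap$. Hence $\mu=0$ on $\de D$. Moreover, $\mu/r$ is smooth and even in $r$.

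\begin{Proposition}\label{prop:mu}
For an undulating solution,
\begin{equation}\label{eq:super}
(\Delta'+b\cdot\nabla+c)\frac\mu r\le0\qquad\text{in }D,
\end{equation}
where $b$ and $c$ are bounded in terms of $n$, $\min_D|W|$ and $\|u\|_{C^4}$. Moreover, $\mu\not\equiv0$. Consequently, if $\mu\ge0$ in $D$, then $\mu>0$ in the interior of $D$.
\end{Proposition}

\begin{proof}
Let $E=\frac N2e$ and $\zeta=a-iy=p-\frac rN$. The equation $\Delta u=-1$ reads $\db p=\frac1N-\frac m2e$. From it we obtain, in this order,
\begin{gather*}
\de a=\tfrac12Q-\tfrac m4e,\qquad\de E=\tfrac N{4r}(Q-E),\qquad\db Q=-\tfrac m{4r}(Q-E),\qquad\de G=-Q\bar p+\tfrac m2ep,\\
\de W=2Q\zeta,\qquad\db W=V:=\tfrac{2a}N-me\zeta,\qquad\de V=\bigl(\tfrac1N-me\bigr)Q-\tfrac m{2r}(Q-E)\zeta .
\end{gather*}
Therefore $L:=Q/W^2$ satisfies
$$
\db L=-AL+C,\qquad A:=\frac m{4r}+\frac{2V}W,\qquad C:=\frac{mE}{4rW^2}.
$$
We apply $\de$, substitute $\de L=\overline{\db L}+2i\de\mu$, and take imaginary parts. This gives
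\begin{align}
\tfrac14(\mu_{rr}+\mu_{tt})+\Re A\,\mu_r+\Im A\,\mu_t+|A|^2\mu&=\Im\bigl(-L\,\de A+\bar AC+\de C\bigr)\nonumber\\
&=\Im\bigl(c_2L^2+c_1L+c_0\bigr),\label{eq:mueq}
\end{align}
where, by the formulas above and $N=m+2$,
\begin{gather*}
c_2=\frac mrW\zeta-\Bigl(\frac2N-2me\Bigr)W+4V\zeta,\qquad c_1=\frac{m(N+2)}{16r^2}-\frac{2mE\zeta}{rW},\\
c_0=-\frac{mE}{4r^2W^2}+\frac{mE\bar V}{2r|W|^2W}.
\end{gather*}
Put $B=G+2ar/N$, so that $W=B+2a^2-2iay$. Then
\begin{gather*}
\Im c_2=-\frac yr\Bigl(mB+\frac{4ar}N\Bigr),\qquad\Im c_1=\frac yr\,\frac{2mEB}{|W|^2},\\
\Im c_0=-\frac yr\,\frac{mE}{|W|^4}\Bigl(EB+2nea^2-\frac{2a^2}N\Bigr).
\end{gather*}
Let $S$ be the value of the right hand side of \eqref{eq:mueq} when $L$ is replaced by $\Re L$, and let $\ell=|W|^2\Re L$. We obtain
\begin{align}
-\frac{r|W|^4}{y}\,S&=mB(\ell-E)^2+\frac{4ar}N\ell^2+2mnEea^2-\frac{4m\,ar}{N^2}E^2\nonumber\\
&=mG(\ell-E)^2+2ar\Bigl(\ell-\frac mNE\Bigr)^2+2mnEea^2 .\label{eq:squares}
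\end{align}
Hence $S\le0$. The right hand side of \eqref{eq:mueq} equals
$$
S+\bigl(2\Re c_2\Re L-\mu\Im c_2+\Re c_1\bigr)\mu .
$$

It remains to examine the coefficients near the axis. The real parts of $W$ and $L$ are even in $r$ and their imaginary parts are odd. For $\zeta$ and $V$ the opposite holds. Thus $\Im A$, $\Re c_2$ and $\mu\Im c_2$ are bounded, $\Re A=\frac m{4r}+O(r)$, and $\Re c_1-|A|^2=\frac m{4r^2}+O(1)$. So \eqref{eq:mueq} has the form
$$
\Delta\mu-\frac m{r^2}\mu+O(r)\mu_r+O(1)\mu_t+O(1)\mu=4S .
$$
Since $\Delta\mu-m\mu/r^2=r\Delta'(\mu/r)$, this is \eqref{eq:super}. On the axis we have $\ell=Q=E>0$, so \eqref{eq:squares} is positive for small $r>0$. Hence $S\not\equiv0$ and $\mu\not\equiv0$. The last assertion is the strong maximum principle.
\end{proof}

\begin{Proposition}\label{prop:curv}
If an undulating solution has $\mu\ge0$ in $D$, then
\begin{equation}\label{eq:curv}
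q_s\ge\frac{(q-k)\,\tilde q\,y}{re}\qquad\text{and}\qquad\de_s\Bigl(\frac{r^2\kappa}q-\frac{r^2}2\Bigr)<0\qquad\text{on }\Gamma_0 .
\end{equation}
\end{Proposition}

\begin{proof}
Near $\Gamma$ we write $Q/W^2=(Q/p^2)(2a+G/p)^{-2}$. Here $-|p|^2\Im(Q/p^2)$ is the derivative of $|\nabla u|$ along the level curves of $u$, oriented like $\Gamma$. At distance $d$ from $\Gamma$ we have $u=d+O(d^2)$ and $|\nabla u|=1-qd+O(d^2)$. Hence $\de_\nu\Im(Q/p^2)=-q_s$ on $\Gamma$. With \eqref{eq:robin} we get
$$
0\ge4a^2\de_\nu\mu=-q_s+\frac{(q-k)\,\tilde q\,y}{a},
$$
which is the first inequality. Since $r_s=-y$ and $(r\kappa)_s=-ky$, it implies
$$
\frac{q^2}{r}\,\de_s\Bigl(\frac{r^2\kappa}q-\frac{r^2}2\Bigr)=yq(q-k-\kappa)-r\kappa q_s\le y\Bigl(\frac{(q-k)(\kappa-q)}{Ne}-q\kappa\Bigr).
$$
If $\kappa\le q$, the right hand side is negative. If $\kappa>q$, then $q-k<Ne$ by \eqref{eq:qk}, and it is negative by Lemma~\ref{lem:qkappa}.
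\end{proof}

\section{The linearized problem}\label{sec:lin}

Fix an undulating solution. Let $\cV$ be the space of functions $v(r,t)$ which are harmonic in $\Omega_\phi$, analytic up to the boundary, even in $t$, and such that $v-\beta u_t$ is even about $t=T$ for some $\beta\in\R$. For $v\in\cV$ we define
$$
\Phi_v:=\frac{v_ru_{tt}-v_tu_{rt}}r=u_{tt}\frac{v_r}r+\kappa_tv_t,\qquad\chi_v:=\frac{\de_\nu v}q-v\quad\text{on }\Gamma .
$$
Neither expression changes if a multiple of $u_t$ is added to $v$. Hence both are even about the two sides. The space of \emph{Jacobi fields} is $\cJ:=\{v\in\cV:\chi_v=0\}$. By \eqref{eq:robin},
\begin{equation}\label{eq:wronsk}
r\Phi_v=q\bigl((v+\chi_v)\,\de_su_t-u_t\,\de_sv\bigr)\qquad\text{on }\Gamma .
\end{equation}

We record an elementary fact.
\begin{itemize}
\item[(H)] Let $\Delta\psi=0$, with $\psi$ analytic and nonconstant near a point $x_0$ off the axis, and let $\nabla\psi(x_0)=0$. The leading Taylor term $P$ of $\psi-\psi(x_0)$ is then a planar harmonic polynomial of degree $d\ge2$. For $\xi\ne0$, the polynomial $\xi\cdot\nabla P$ changes sign. If $d\ge3$, it does so in every half-plane bounded by a line through $x_0$.
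\end{itemize}

\begin{Lemma}\label{lem:touch}
Let $v\in\cV$ be nonconstant.
\begin{itemize}
\item[(i)] If $\Phi_v(x_*)=0$, then $\Phi_v=O(|x-x_*|^2)$.
\item[(ii)] If $\Phi_v\le0$ in $D$ and $\de_s\chi_v\le0$ on $\Gamma_0$, then $\Phi_v\le-c|x-x_*|^2$ in $D$ for some $c>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $\Phi=\Phi_v$, $\chi=\chi_v$ and $\eta=u_t$, and let $\Phi(x_0)=0$ with $x_0\in D$. By Lemma~\ref{lem:mono}, there is $\beta$ such that $\psi=v-\beta\eta$ satisfies $\nabla\psi(x_0)=0$ if $x_0$ is off the axis, and $\psi_t(x_0)=\psi_{rr}(x_0)=0$ if $x_0$ is on the axis. The function $\psi$ is not constant, since $v$ is even and $\eta$ is odd in $t$. Let $P$ be the leading term of $\psi-\psi(x_0)$ and $d$ its degree. We first show that the hypotheses of (ii) force $x_0=x_*$.

\emph{Points off the axis and off $\Gamma$.} The leading term of $r\Phi$ is $\xi\cdot\nabla P$, with $\xi=(\eta_t,-\eta_r)(x_0)\ne0$. By reflection, $\Phi\le0$ in a full neighbourhood of $x_0$. This contradicts (H).

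\emph{Points of $\Gamma$.} By (H) we must have $d=2$, and then $\de_\tau(r\Phi)=0<\de_\nu(r\Phi)$ at $x_0$. Put $\lambda=D^2\psi(\nu,\nu)=-D^2\psi(\tau,\tau)$ at $x_0$. Differentiating $\de_\nu\psi=q(\psi+\chi)$ along $\Gamma$ gives $D^2\psi(\nu,\tau)=q\chi_s$ there. Hence
\begin{equation}\label{eq:bdry}
\lambda\eta_\nu+q\chi_s\eta_\tau=0,\qquad\lambda\eta_\tau-q\chi_s\eta_\nu>0 .
\end{equation}
If $x_0\in\Gamma_0$, then $\eta_\nu=q\eta<0$. Eliminating $\lambda$, we get $-q\chi_s|\nabla\eta|^2/\eta_\nu>0$, contrary to $\chi_s\le0$.

If $x_0$ is an endpoint of $\Gamma_0$, then $\eta=\eta_\nu=\chi_s=0$ at $x_0$, and \eqref{eq:bdry} gives $\lambda\eta_\tau>0$. At both endpoints $\chi_{ss}\eta_\tau\ge0$, by Lemma~\ref{lem:mono}(ii) and the monotonicity of $\chi$. Measuring $s$ from $x_0$, we obtain from \eqref{eq:wronsk} that
$$
r\Phi=\tfrac q2(\chi_{ss}+\lambda)\eta_\tau\,s^2+O(|s|^3)\qquad\text{on }\Gamma .
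$$
This is positive for small $s\ne0$, a contradiction.

\emph{Points of the axis.} We move $x_0$ to the origin. Now $d\ge3$, $\Delta P=0$, and $P(0,t)=\gamma t^d$ with $\gamma\ne0$. The polynomial $P_r/r$ is $\Delta'$-harmonic and equals $-\gamma d(d-1)t^{d-2}/n$ on the axis, so it changes sign. If $x_0\ne x_*$, then $u_{tt}(x_0)P_r/r$ is the leading term of $\Phi$, which is again a contradiction.

Finally let $x_0=x_*$. Then $u_{tt}=n\kappa_t(x_*)\,t+O(r^2+t^2)$, so the leading term of $\Phi$ is $\kappa_t(x_*)\Pi$, where
$$
\Pi=n\,t\,\frac{P_r}r+P_t,\qquad\Pi(0,t)=-\gamma d(d-2)t^{d-1}.
$$
This proves (i). If $d\ge4$, then $\Pi$ has mean zero on the unit sphere of $\R^{n+2}\times\R$. Indeed, $P_r/r$ is orthogonal to $t$ on that sphere, and $P_t$ is orthogonal to $r^2$ on the unit sphere of $\R^n\times\R$. Under the hypotheses of (ii) we therefore have $d=3$, and $\Pi=-3\gamma(t^2+r^2/n)$ is negative definite. This proves (ii).
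\end{proof}

We call an undulating solution \emph{regular} if
$$
\mu\ge0\ \text{ in }D\qquad\text{and}\qquad\Phi_J\le0\ \text{ in }D\ \text{ for some }J\in\cJ\setminus\{0\}.
$$
Note that $\cJ$ contains no nonzero constant.

\begin{Proposition}\label{prop:nondeg}
For a regular solution, $\Phi_J<0$ in all of $D$ and $\cJ=\R J$. Moreover,
\begin{equation}\label{eq:Jsigns}
J(\phi(0),0)>0>J(\phi(T),T),\qquad\de_s(J/u_t)>0\quad\text{on }\Gamma_0 .
\end{equation}
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:touch}, $\Phi_J\le-c|x-x_*|^2$. Suppose that $\Phi_J(x_*)=0$, and consider the harmonic function
$$
Z:=ru_r+tu_t-u+\frac{r^2}{2n}\in\cV .
$$
By \eqref{eq:hess}, $n\chi_Z=r^2\kappa/q-r^2/2$. Hence $\de_s\chi_Z<0$ on $\Gamma_0$, by Proposition~\ref{prop:curv}. Also $Z_t(x_*)=t_*u_{tt}(x_*)=0$, so $\Phi_Z(x_*)=0$ and $\Phi_Z=O(|x-x_*|^2)$. Consequently there is a least $C\in\R$ with $\Phi_{Z+CJ}\le0$ in $D$. The function $Z+CJ$ is nonconstant, because $\chi_{Z+CJ}=\chi_Z$ is. Lemma~\ref{lem:touch}(ii) gives $\Phi_{Z+CJ}\le-c|x-x_*|^2$, while $\Phi_J=O(|x-x_*|^2)$. So $C$ can be decreased, a contradiction. Thus $\Phi_J<0$ in $D$.

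Given $v\in\cJ$, let $C=\max_D\Phi_v/|\Phi_J|$. Then $\Phi_{v+CJ}$ is nonpositive and has a zero. By what we have just proved, $v+CJ=0$. Finally, \eqref{eq:Jsigns} follows from \eqref{eq:wronsk} and Lemma~\ref{lem:mono}.
\end{proof}

\section{Proof of Theorem~\ref{th:family}}\label{sec:family}

Let $C^{j,\alpha}_{p,e}$ denote the space of even, $2\pi$-periodic functions of class $C^{j,\alpha}$. For $T>0$ and a positive $\varphi\in C^{2,\alpha}_{p,e}$, put $\phi(t)=\varphi(\pi t/T)$, and let $u$ be the periodic solution of $-\Delta u=1$ in $\Omega_\phi$ with zero boundary values. Define $H(T,\varphi):=\de_\nu u+1\in C^{1,\alpha}_{p,e}$, regarded as a function of $\pi t/T$. When the problem is pulled back to a fixed cylinder as in \cite[Section 2]{FMW}, its coefficients depend analytically on $(T,\varphi)$. Hence $H$ is real analytic.

At a zero of $H$, a variation $(\dot T,\dot\varphi)$ changes $u$ at the rate $v$, where $v$ is harmonic and equals the normal velocity on $\Gamma$. Moreover, $v$ is even in $t$, and $v+\dot Tu_t$ is even about $t=T$. By \eqref{eq:hess},
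$$
DH(T,\varphi)(\dot T,\dot\varphi)=\de_\nu v-qv .
$$
Up to isomorphisms, $D_\varphi H$ is thus the Dirichlet-to-Neumann operator minus $q$, which is Fredholm of index $0$. So $DH$ has index $1$. At an undulating solution, $(\dot T,\dot\varphi)\mapsto v$ maps $\ker DH$ injectively into $\cJ$; the analyticity of $v$ up to $\Gamma$ follows from elliptic regularity for the Robin problem.

We also recall the maximum principle in domains of small measure \cite[Proposition 1.1]{BN}. If $(\Delta'+b\cdot\nabla+c)f\le0$ in a bounded open set and $f\ge0$ on its boundary, then $f\ge0$, provided that the measure of the set is small in terms of its diameter and of the bounds for $b$ and $c$. We apply it to the set $\{\mu<0\}$ in $\R^{n+2}\times\R$ and use Proposition~\ref{prop:mu}. This gives the following.
\begin{itemize}
\item[(M)] Suppose that undulating solutions converge smoothly, together with their half-periods, to an undulating solution or to the cylinder. If the measure of $D\cap\{\mu<0\}$ tends to zero, then eventually $\mu\ge0$ in $D$.
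\end{itemize}

\medskip\noindent\emph{Step 1: the local branch consists of regular solutions.}
Let $\omega=\lambda_*/n$ and $I(r)=h(\omega r)/h(\lambda_*)$. Then
$$
(r^mI')'=\omega^2r^mI,\qquad I(n)=1,\qquad I'(n)=\frac1n,
$$
and $I$ and $I'/r$ are positive. We rescale the curve of \cite[Theorem 1.1]{FMW} with one periodic variable. This gives a smooth curve of zeros of $H$, with half-periods $T(\varepsilon)$, $T(0)=\pi/\omega$, and with profiles $n+\varepsilon\cos\theta+O(\varepsilon^2)$, where $\theta=\pi t/T(\varepsilon)$. The corresponding solutions satisfy
\begin{equation}\label{eq:exp}
u^\varepsilon=\frac{n^2-r^2}{2n}+\varepsilon I(r)\cos\theta+O(\varepsilon^2),\qquad J:=\de_\varepsilon u^\varepsilon=I(r)\cos\theta+O(\varepsilon)
\end{equation}
on a period. These expansions hold in $C^2$ and $C^1$, respectively, up to the boundary, and with all derivatives in the interior. For small $\varepsilon>0$ the solutions are undulating, and their neck size $n-\varepsilon+O(\varepsilon^2)$ can be taken as the parameter. Moreover,
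$$
\Phi_J=-\varepsilon\omega^2\frac{II'}r+O(\varepsilon^2)<0 .
$$

For the cylinder, $Q=\frac1{2n}$, $a=\frac r{nN}$ and $W=W_0:=\frac1N(1+r^2/n^2)$. Since $\Im Q=u_{rt}$ and $\Im W=-2ay$, we get
$$
\mu=\varepsilon\omega W_0^{-2}\,g(r)\sin\theta+O(\varepsilon^2),\qquad g:=\frac{2r}{n^2+r^2}I-I' .
$$
The function $r^m(n^2+r^2)g$ vanishes at $r=0$ and $r=n$. Its derivative is
$$
r^mI\,\bigl(2n-\omega^2(n^2+r^2)\bigr),
$$
in which the last factor is strictly decreasing. Hence $g>0$ in $(0,n)$. By (M), $\mu\ge0$ for small $\varepsilon>0$.

\medskip\noindent\emph{Step 2: local continuation.}
At a regular solution, $\ker DH$ is one-dimensional by Proposition~\ref{prop:nondeg}, so $DH$ is onto. The nearby zeros of $H$ therefore form an analytic curve, whose tangent corresponds to $J$. The same argument works in $C^{j,\alpha}_{p,e}$ for every $j\ge2$, so the solutions on the curve depend smoothly on all variables up to the boundary. By \eqref{eq:Jsigns}, the curve can be parametrized by the neck size $\varphi(\pi)$. Near the given solution, its elements are undulating by Lemma~\ref{lem:mono}, and they satisfy $\Phi_J<0$ by continuity. They satisfy $\mu\ge0$ by (M), since the given solution has $\mu>0$ in the interior of $D$. So they are regular.

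\medskip\noindent\emph{Step 3: limits.}
Let regular solutions converge smoothly to an undulating solution. The inequality $\mu\ge0$ passes to the limit. The operators $DH$ converge in norm to a Fredholm operator. Hence the unit vectors of their kernels which correspond to $J$ subconverge to a nonzero element of its kernel. The associated Jacobi field is nonzero and has $\Phi_J\le0$. So the limit is regular.

\medskip\noindent\emph{Step 4: conclusion.}
Let $(\rho_0,n)$ be the maximal interval on which the branch of Step 1 continues as an analytic curve of regular solutions parametrized by the neck size. Suppose that $\rho_0>0$. By Lemma~\ref{lem:comp}(i) and Step 3, the curve accumulates at a regular solution with neck size $\rho_0$. By the local uniqueness in Step 2, it then extends beyond $\rho_0$, a contradiction. Hence $\rho_0=0$.

Part (ii) holds by construction, and (iii) is Lemma~\ref{lem:comp}(ii). By \eqref{eq:Jsigns}, $\phi_\rho(0)$ has a negative derivative with respect to $\rho$. Together with (ii) and (iii), this gives (i).
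\qed

\section{Proof of Theorem~\ref{th:class}}\label{sec:class}

Let $U^\rho$ be the solution in $\Omega_{\phi_\rho}$, and let $U^n=(n^2-r^2)/(2n)$. We call the translates in $t$ of $U^\rho$, $0<\rho\le n$, the \emph{models}. For $\rho<n$ we normalize $J=-\de_\rho U^\rho$, so that $\Phi_J<0$.

The \emph{jet} of a rotational solution $u$ at a point is the triple $ju:=(r,\kappa,u_t)$. By Lemma~\ref{lem:basic}, it lies in
$$
\cO:=\bigl\{(r,\kappa,\eta):\ r\ge0,\ \kappa>1/N,\ |\eta|<1,\ r^2\kappa^2+\eta^2\le1\bigr\}.
$$
The jets of the cylinder form the segment $\cC=\{(r,1/n,0):0\le r\le n\}$. Let $\cX$ be the set of triples $(\rho,r,t)$ with $0<\rho<n$, $t\in\R/2T_\rho\Z$ and $0\le r\le\phi_\rho(t)$.

\begin{Proposition}\label{prop:fol}
The map $(\rho,r,t)\mapsto jU^\rho(r,t)$ is a diffeomorphism of $\cX$ onto $\cO\setminus\cC$. If the jets of a sequence in $\cX$ converge to a point of $\cC$, then $\rho\to n$ along the sequence.
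\end{Proposition}

\begin{proof}
The image avoids $\cC$ by Lemma~\ref{lem:mono}. The Jacobian of the map is $\pm\Phi_J\ne0$. The functions $r$ and $1-|\nabla U^\rho|^2$ vanish exactly on the axis and on $\Gamma$, respectively, and they do so to first order. So the map is a local diffeomorphism of manifolds with boundary.

We claim that jets $jU^{\rho_i}(r_i,t_i)$ with $\rho_i\to0$ cannot converge in $\cO$. Suppose that they do. By symmetry we may assume $0\le t_i\le T_{\rho_i}$. By Lemma~\ref{lem:comp}(ii) we have $t_i\to N$, since otherwise $\kappa\to1/N$ along a subsequence. Hence also $r_i\to0$. Consider the mean value
$$
\bar y(r,t)=nr^{-n}\int_0^ry(\sigma,t)\,\sigma^m\,d\sigma,\qquad\text{which satisfies}\quad\bar y_t=1-n\kappa .
$$
We have $y\ge\bar y$ in $D$, because $y_r=r\kappa_t\ge0$. Fix $0<t_0<N$. As $\kappa$ increases with $t$, it is bounded on the segment from $(r_i,t_0)$ to $(r_i,t_i)$, independently of $i$ and $t_0$. Therefore
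$$
y(r_i,t_i)\ge\bar y(r_i,t_0)-C(t_i-t_0)\longrightarrow\frac{t_0}N-C(N-t_0).
$$
Letting $t_0\to N$, we see that the limit jet has $|\eta|=1$. This proves the claim.

The claim implies the last assertion. Together with Theorem~\ref{th:family}(ii), it also shows that the map $\cX\to\cO\setminus\cC$ is proper. So the map is a covering of the connected set $\cO\setminus\cC$. For $0<\rho<n$, the jet $(\rho,1/\rho,0)$ can only occur at a neck of size $\rho$, and thus has exactly one preimage. The covering therefore has one sheet.
\end{proof}

For a function $v(r,t)$, put
$$
M_v(r,t):=\int_0^rv_t(\sigma,t)\,\sigma^m\,d\sigma .
$$
If $v$ is harmonic, then $\nabla M_v=r^m(v_t,-v_r)$. For a rotational solution, $\de_tM_u=-w$, with $w$ as in \eqref{eq:w}. By Proposition~\ref{prop:fol}, there is a continuous function $\cM$ on $\cO$, smooth off $\cC$, such that
\begin{equation}\label{eq:defM}
M_U=\cM(jU)\qquad\text{for every model }U .
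\end{equation}
It vanishes on $\cC$ and for $r=0$. For $r>0$ we regard $\cM$ as a function of $r$ and $\nabla u=(-r\kappa,\eta)$, and we denote by $\xi\in\R^2$ its gradient with respect to $\nabla u$.

\begin{Lemma}\label{lem:xi}
At a jet in $\cO\setminus\cC$ with $r>0$ we have $\xi\ne0$. If $r^2\kappa^2+\eta^2=1$, then moreover $\xi\cdot\tau\ne0$, where $\tau=(\eta,r\kappa)$.
\end{Lemma}

\begin{proof}
By symmetry, it suffices to consider the jets of $U=U^\rho$ in its cell $D$. Differentiating \eqref{eq:defM} with respect to $t$ and $\rho$, we get
\begin{equation}\label{eq:xi}
\xi\cdot\nabla U_t=-w,\qquad\xi\cdot\nabla J=M_J .
\end{equation}
For $r>0$, the function $w$ is positive on the side $t=0$, negative on the side $t=T$, and strictly decreasing in $t$. On $\Gamma_0$,
\begin{equation}\label{eq:wM}
\de_sw=r^mqU_t<0,\qquad\de_sM_J=-r^mqJ .
\end{equation}
So the zeros of $w$ in $D\cap\{r>0\}$ form a graph $t=t(r)$, which joins $x_*$ to the unique zero $x_1$ of $w$ on $\Gamma_0$. Its slope is $U_{tt}/U_{rt}$, and hence
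$$
\frac{d}{dr}M_J(r,t(r))=r^m\Bigl(J_t-J_r\frac{U_{tt}}{U_{rt}}\Bigr)=\frac{r^m\Phi_J}{\kappa_t}<0 .
$$
As $M_J(x_*)=0$, we find that $M_J<0$ on this graph. By \eqref{eq:xi}, $\xi\ne0$.

Now let $x_0\in\Gamma\cap D$. The function $U_t(x_0)J-J(x_0)U_t$ vanishes at $x_0$, and so does its normal derivative. Its gradient at $x_0$ is thus a multiple of $\tau$. By \eqref{eq:xi}, it is enough to show that
$$
\Upsilon:=U_tM_J+Jw\ne0\qquad\text{on }\Gamma\cap D .
$$
At the endpoints, $\Upsilon=Jw\ne0$ by \eqref{eq:Jsigns}. On $\Gamma_0$, \eqref{eq:wM} gives $\de_s(\Upsilon/U_t)=w\,\de_s(J/U_t)$. By \eqref{eq:Jsigns}, $\Upsilon/U_t$ is therefore largest at $x_1$, where it equals $M_J(x_1)<0$.
\end{proof}

For an arbitrary rotational solution $u$, define
$$
\cE_u:=M_u-\cM(ju).
$$
This function vanishes on the axis. If $u$ is a model, it vanishes identically.

\begin{Proposition}\label{prop:max}
If $\cE_u$ has a local extremum, relative to the closed meridian domain, at a point $x_0$ off the axis, then $u$ is a model.
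\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:fol}, there is a model $U$ with $jU(x_0)=ju(x_0)$. The point $x_0$ is interior to both domains if $|\nabla u(x_0)|<1$. Otherwise it lies on both free boundaries, which then have the same normal at $x_0$. The function $v=u-U$ extends harmonically to a neighbourhood of $x_0$, and $\nabla v(x_0)=0$.

Suppose that $v$ is not constant. Let $P$ be the leading term of $v-v(x_0)$, of degree $d\ge2$. Then $M_u-M_U=M_v(x_0)+O(|x-x_0|^d)$. We claim that
\begin{equation}\label{eq:Eexp}
\cE_u(x)=\cE_u(x_0)-\xi\cdot\nabla P+O(|x-x_0|^d)
\end{equation}
for a constant vector $\xi\ne0$, with $\xi\cdot\tau\ne0$ if $x_0\in\Gamma$.

If $U$ is not the cylinder, this follows from \eqref{eq:defM}, Taylor's formula and Lemma~\ref{lem:xi}. At a boundary point we use any smooth extension of $\cM$; then \eqref{eq:defM} holds to infinite order at $x_0$, which suffices.

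Let $U=U^n$. For $r$ bounded away from zero, the gradient of $I(r)\cos\theta$ is bounded away from zero. By \eqref{eq:exp}, we then have $|\nabla u^\varepsilon-\nabla U^n|\ge c\varepsilon$ and
$$
M_{u^\varepsilon}=K(r)\,u^\varepsilon_t+O(\varepsilon^2),\qquad K(r):=\frac1{I(r)}\int_0^rI(\sigma)\,\sigma^m\,d\sigma>0 .
$$
With the last assertion of Proposition~\ref{prop:fol}, this yields $\cM(ju)=K(r)v_t+O(|\nabla v|^2)$ near $x_0$. So \eqref{eq:Eexp} holds with $\xi=(0,K)$. If $x_0\in\Gamma$, then $\tau=(0,1)$. The claim is proved.

By (H), \eqref{eq:Eexp} excludes an extremum unless $x_0\in\Gamma$ and $d=2$. In that case, \eqref{eq:hess} shows that $\nu$ and $\tau$ are eigenvectors of the nonzero trace free matrix $D^2P$. The derivative of $\xi\cdot\nabla P$ in the direction $\tau$ is then a nonzero multiple of $\xi\cdot\tau$. So $\cE_u$ has no extremum at $x_0$, even along $\Gamma$.

Hence $v$ is constant near $x_0$. By analyticity, $\nabla u=\nabla U$ on the intersection of the two domains, which is connected. Each free boundary is exactly the set where the gradient has length $1$. So the domains coincide and $u=U$.
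\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:class} (completed)]
If $\Omega$ is bounded, it is a ball of radius $N$ by \cite{Se}. Let $\Omega$ be unbounded. Ros and Sicbaldi \cite[Theorems 2.7 and 2.8]{RS} proved that an unbounded Serrin domain within bounded distance of a line is congruent to $\Omega_\phi$, for a bounded $C^2$ function $\phi:\R\to(0,\infty)$. So we may assume that $u$ is a rotational solution.

By Lemmas~\ref{lem:reg} and~\ref{lem:flux}, every sequence of translates of $u$ subconverges smoothly on compact sets to a rotational solution. Take points along which $|\cE_u|$ tends to its supremum, and translate them to $\{t=0\}$. In the limit we obtain a rotational solution $\tilde u$ such that $|\cE_{\tilde u}|$ attains its maximum, and this maximum equals $\sup|\cE_u|$. If it were positive, it would be attained off the axis. Then $\tilde u$ would be a model by Proposition~\ref{prop:max}, and $\cE_{\tilde u}$ would vanish, a contradiction.

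Thus $\cE_u\equiv0$, and Proposition~\ref{prop:max} shows that $u$ itself is a model. The parameter is unique, since $\rho=\min\phi$.
\end{proof}

\end{document}
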